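\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath, amsfonts, amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Qcal}{\mathcal{Q}}
\newcommand{\alphaGW}{\alpha_{\mathrm{GW}}}
\newcommand{\KGW}{K_{\mathrm{GW}}}
\DeclareMathOperator{\sdp}{SDP}
\DeclareMathOperator{\cutp}{CUT}
\DeclareMathOperator{\sgn}{sgn}

\title{Four Dimensions Suffice for the Integrality Gap of the
  Maximum-Cut Semidefinite Programming Relaxation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  We determine the $n$-dimensional integrality gap of the maximum-cut
  semidefinite programming relaxation for every $n \geq 4$: the worst
  ratio between the value of a maximum cut and the value of a rank-$n$
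  solution is exactly the Goemans--Williamson constant. This solves
  the factor-revealing problem of Oliveira and Vallentin in these
  dimensions and disproves a conjecture of Avidor and Zwick. The
  threshold $n = 4$ is best possible.
\end{abstract}


\section{Introduction}

Let $S^{n-1}$ be the unit sphere of $\R^n$ and let $x \cdot y$ denote
the Euclidean inner product. For a finite set $V$ and a nonnegative
matrix $A \in \R^{V \times V}$, put
\[
  \sdp_n(A) = \max\biggl\{\, \sum_{x, y \in V} A(x, y)
  (1 - v(x) \cdot v(y)) : v\colon V \to S^{n-1} \,\biggr\}
\]
and $\sdp_\infty(A) = \max_n \sdp_n(A)$. When $A$ is the weighted
adjacency matrix of a graph, $\sdp_1(A)$ is four times the weight of a
maximum cut and $\sdp_\infty(A)$ is its \textit{semidefinite
  programming relaxation}. The \textit{rank} of a solution $v$ is the
dimension of the span of its values. The reciprocal of the
\textit{$n$-dimensional integrality gap} is
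\[
  \alpha_n = \inf\bigl\{\, \sdp_1(A) / \sdp_n(A) :
  \text{$A$ is nonnegative and $\sdp_n(A) > 0$} \,\bigr\}.
\]

Write $\KGW(s) = (2/\pi) \arcsin s$. Goemans and Williamson~\cite{GW}
proved that every $\alpha_n$ is at least
\[
  \alphaGW = \min_{-1 \leq s < 1} \frac{1 - \KGW(s)}{1 - s}
  = 0.87856\ldots.
\]
Throughout, $t = \cos\theta$ is the point where this minimum is
attained. Thus $\tan(\theta/2) = \theta$ and
\[
  \theta = 2.3311223\ldots, \qquad t = -0.6891577\ldots, \qquad
  \KGW(t) = -0.48403\ldots.
\]
Feige and Schechtman~\cite{FS} proved that $\alpha_\infty = \alphaGW$,
using graphs on spheres whose dimension tends to infinity.

In the lowest dimensions the ratio is larger. One has
$\alpha_2 = 32 / (25 + 5\sqrt{5}) = 0.88445\ldots$ by work of Delorme
and Poljak and of Goemans (see~\cite{AZ, OV}). Feige and Schechtman
asked whether instances with a three-dimensional optimal solution can
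have ratio arbitrarily close to $\alphaGW$. Avidor and Zwick~\cite{AZ}
showed that they cannot, since $\alpha_3 \geq 0.8818$, and conjectured
that $\alphaGW$ can be improved in every fixed dimension. Oliveira and
Vallentin~\cite{OV} computed upper bounds such as
$\alpha_4 \leq 0.881693$ and $\alpha_{10000} \leq 0.878695$, all of
them above $\alphaGW$. Recently Chang, Ghoshal, and Lee~\cite{CGL}
(see also~\cite{Gemini}) showed that an $n$-dimensional solution that
also satisfies the triangle inequalities can be rounded with ratio
$\alphaGW + 2^{-O(n)}$. For the basic relaxation the conjecture has
remained open for every $n \geq 4$.


\subsection{The solution of the factor-revealing problem}

Call a continuous function $K\colon [-1, 1] \to \R$ a \textit{cut
  kernel} on $S^{n-1}$, and write $K \in \cutp(S^{n-1})$, if for every
finite $U \subseteq S^{n-1}$ there is a random function
$f\colon U \to \{-1, 1\}$ such that $\E f(x) f(y) = K(x \cdot y)$ for
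all $x, y \in U$. The main theorem of Oliveira and
Vallentin~\cite[Theorem~1.1]{OV} states that, for $n \geq 2$, the
number $\alpha_n$ is the optimal value of
\begin{equation}
  \label{eq:program}
  \begin{array}{r@{\ }l}
    \sup & \alpha\\
    & 1 - K(s) \geq \alpha (1 - s) \quad \text{for all $s \in [-1, 1]$},\\
    & K \in \cutp(S^{n-1}).
  \end{array}
\end{equation}
Rounding by a random hyperplane gives the feasible solution
$(\KGW, \alphaGW)$.

\begin{theorem}
  \label{thm:main}
  If $n \geq 4$, then $\alpha_n = \alphaGW$, and $(\KGW, \alphaGW)$ is
  the only optimal solution of~\eqref{eq:program}.
\end{theorem}

In view of the bound of Avidor and Zwick, $\alpha_n = \alphaGW$ holds
if and only if $n \geq 4$. The only value of the sequence left
undetermined is $\alpha_3$, for which we have no new bound.

Theorem~\ref{thm:main} comes from a sharp inequality on $S^3$. Let
$\omega$ be the uniform probability measure on $S^3$ and let
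$\langle \cdot, \cdot \rangle$ be the inner product of $L^2(\omega)$.
Let $(T_s f)(x)$ be the average of $f$ over
$\{\, y \in S^3 : x \cdot y = s \,\}$, and set $T = T_t$. For
$a \in S^3$, the function $h_a(x) = \sgn(a \cdot x)$ satisfies
$\langle h_a, T_s h_a \rangle = \KGW(s)$, by Grothendieck's identity.
The next theorem says that the hemispheres are exactly the maximum cuts
of the graph on $S^3$ in which two points are adjacent when their inner
product equals~$t$.

\begin{theorem}
  \label{thm:sphere}
  For every measurable $f\colon S^3 \to [-1, 1]$ there is $a \in S^3$
  such that
  \[
    \langle f, T f \rangle \geq \KGW(t) + 10^{-3} \int_{S^3}
    |a \cdot x|\, |f(x) - h_a(x)|\, d\omega(x).
  \]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main} from
  Theorem~\ref{thm:sphere}]
Let $(K, \alpha)$ be feasible for~\eqref{eq:program} with
$\alpha \geq \alphaGW$, so that $K(t) \leq \KGW(t)$. It suffices to
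show that $K = \KGW$.

Since $n \geq 4$, we have $K \in \cutp(S^3)$. Take finite measurable
partitions $\Pcal_m$ of $S^3$ whose maximum cell diameter tends to~$0$,
and pick a point in each cell. Apply the definition of a cut kernel to
these points and extend the resulting random signs to a random function
$f_m\colon S^3 \to \{-1, 1\}$ that is constant on cells. As $K$ is
uniformly continuous, $\E \langle f_m, T_s f_m \rangle \to K(s)$ for
every~$s$.

Let $a_m$ be the point that Theorem~\ref{thm:sphere} assigns to $f_m$.
From $K(t) \leq \KGW(t)$ we get
$\E \int |a_m \cdot x|\, |f_m - h_{a_m}|\, d\omega \to 0$. The measure
of the band $|a \cdot x| \leq \eta$ does not depend on $a$ and tends
to~$0$ with $\eta$, so $\E \|f_m - h_{a_m}\|_1 \to 0$. Finally,
$|\langle f_m, T_s f_m \rangle - \KGW(s)| \leq 2 \|f_m - h_{a_m}\|_1$,
and hence $K(s) = \KGW(s)$ for every~$s$.
\end{proof}

Feige and Schechtman join all pairs with inner product \textit{at
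  most}~$t$. For that graph hemispheres are optimal by symmetrization,
and high dimension is needed to make most edges have inner product
close to~$t$. Symmetrization is not available for a single inner
product, and indeed the analogue of Theorem~\ref{thm:sphere} fails on
$S^1$ and $S^2$~\cite{AZ}. The closely related grasshopper problem on
$S^2$ also has optimal sets other than hemispheres at most
angles~\cite{CGKP, LCKPG}.

Theorem~\ref{thm:sphere} is proved in~\S\ref{sec:proof} by comparing
$f$ directly with the hemisphere that points towards its center of
mass. The numerical input consists of a short list of values of
elementary functions, which can be checked on a calculator.
In~\S\ref{sec:instances} we construct finite instances with ratio
arbitrarily close to $\alphaGW$ for which every optimal solution of the
relaxation has rank at most~$4$. This is the setting in which Avidor
and Zwick stated their conjecture.


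\section{Proof of Theorem~\ref{thm:sphere}}
\label{sec:proof}

Write the points of $S^3$ as $x = (\sin\beta, \zeta \cos\beta)$, with
$|\beta| \leq \pi/2$ and $\zeta \in S^2$. Then
$d\omega = (2/\pi) \cos^2\beta\, d\beta\, d\zeta$, where $d\zeta$ is
the uniform probability measure on $S^2$. By the Funk--Hecke formula,
$T$ acts on the spherical harmonics of degree $k - 1$ as multiplication
by
\[
  \lambda_k = \frac{\sin k\theta}{k \sin\theta} \qquad (k \geq 1).
\]

Fix a measurable $f\colon S^3 \to [-1, 1]$. After a rotation we may
assume that $\langle f, x_1 \rangle \geq 0$ and
$\langle f, x_i \rangle = 0$ for $i = 2, 3, 4$. Put $h = \sgn x_1$ and
$g = (h - f)/2$. Then
\begin{equation}
  \label{eq:g}
  0 \leq g h \leq 1 \qquad\text{and}\qquad
  \langle g, x_i \rangle = 0 \quad \text{for $i = 2, 3, 4$}.
\end{equation}
Set
\[
  \mu = \langle g, x_1 \rangle = \int |x_1|\, |g|\, d\omega
  \qquad\text{and}\qquad
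  w(\beta) = \min\{1, |\cot\theta \tan\beta|\},
\]
and note that $|\cot\theta| = 0.95107\ldots$.

\begin{lemma}
  \label{lem:expand}
  We have
  \[
    \langle f, T f \rangle = \KGW(t) + 4 \int w |g|\, d\omega
    + 4 \langle g, T g \rangle.
  \]
  Moreover $2\mu < 1$, and if $\mu \geq 1/40$, then
  $\langle f, T f \rangle \geq \KGW(t) + 10^{-3}$.
\end{lemma}

\begin{proof}
A coordinate of a uniform point of $S^2$ is uniform on $[-1, 1]$. So if
$y$ is uniform subject to $x \cdot y = t$, then
$y_1 = \cos\theta \sin\beta + \tau \sin\theta \cos\beta$ with $\tau$
uniform on $[-1, 1]$. Averaging $\sgn y_1$ gives $T h = -w h$, and the
identity follows on expanding $f = h - 2g$.

Next, $0 \leq \langle f, x_1 \rangle = 4/(3\pi) - 2\mu$, so $2\mu < 1$.
We have $\lambda_2 = t$ and $\lambda_k \geq -0.2181$ for $k \neq 2$:
indeed $\lambda_1, \lambda_3, \lambda_4, \lambda_6$ are positive,
$\lambda_5 = -0.21803\ldots$, and
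$|\lambda_k| \leq 1/(7 \sin\theta) < 0.2$ for $k \geq 7$. The linear
part of $f$ has squared norm $4 \langle f, x_1 \rangle^2$, and
$\|f\|_2 \leq 1$. Hence for $\mu \geq 1/40$,
\[
  \langle f, T f \rangle \geq -0.2181 - 4 (|t| - 0.2181)
  \Bigl( \frac{4}{3\pi} - \frac{1}{20} \Bigr)^2
  \geq -0.4823 > \KGW(t) + 10^{-3}. \qedhere
\]
\end{proof}

It remains to bound $-\langle g, T g \rangle$ by $\int w |g|\, d\omega$
when $\mu < 1/40$. To this end we insert between the two a quadratic
form that acts on each meridian separately.

Let $\kappa = 7/2$ and let $\Gamma$ be the Green function of
$\kappa^2 - d^2/d\beta^2$ on $[-\pi/2, \pi/2]$ with Dirichlet boundary
conditions. It is symmetric and nonnegative, and for
$\gamma \leq \beta$,
\begin{equation}
  \label{eq:green}
  \Gamma(\beta, \gamma)
  = \frac{\sinh \kappa(\frac{\pi}{2} + \gamma)\,
    \sinh \kappa(\frac{\pi}{2} - \beta)}{\kappa \sinh \kappa\pi}
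  \leq \frac{e^{-\kappa(\pi/2 - \gamma)}
    \sinh \kappa(\frac{\pi}{2} - \beta)}{\kappa}
  \leq \frac{e^{-\kappa(\beta - \gamma)}}{2\kappa}.
\end{equation}
For $v \in L^2(-\pi/2, \pi/2)$ define
\[
  Q(v) = 3 \iint \Gamma(\beta, \gamma) v(\beta) v(\gamma)\,
  d\beta\, d\gamma
  + 0.045 \Bigl( \int v \cos^5\beta\, d\beta \Bigr)^2
  + 0.9 \int v^2 \sin^2\beta\, d\beta,
\]
and put
\[
  \Qcal(g) = \int_{S^2} Q(v_\zeta)\, d\zeta + \frac{4}{5} \mu^2,
  \qquad\text{where}\quad
  v_\zeta(\beta) = \sqrt{2/\pi}\, g(\sin\beta, \zeta\cos\beta) \cos\beta.
\]
The first of the two bounds we need uses only the orthogonality
relations in~\eqref{eq:g}.

\begin{lemma}
  \label{lem:spectral}
  We have $\langle g, T g \rangle + \Qcal(g) \geq 0$.
\end{lemma}

\begin{proof}
\textit{Step 1: reduction to tridiagonal forms.}
We use the standard basis of spherical harmonics on $S^3$;
see~\cite[Chapters~6 and~9]{AAR}. Fix $j \geq 0$ and put
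$\ell = j(j+1)$. For $k \geq j + 1$, let $\psi_k$ be the positive
multiple of $\cos^{j+1}\beta\; C_{k-j-1}^{(j+1)}(\sin\beta)$ with
norm~$1$ in $L^2(-\pi/2, \pi/2)$, where $C_m^{(\nu)}$ is the Gegenbauer
polynomial. The $\psi_k$ form an orthonormal basis. In terms of them,
the differential equation and the three-term recurrence of the
Gegenbauer polynomials read
\begin{equation}
  \label{eq:gegenbauer}
  -\psi_k'' + \ell \tan^2\beta\, \psi_k = (k^2 - \ell) \psi_k,
  \qquad
  \sin\beta\, \psi_k = a_{k-1} \psi_{k-1} + a_k \psi_{k+1},
\end{equation}
where $a_k = \frac12 \bigl(1 - \frac{\ell}{k(k+1)}\bigr)^{1/2}$, so
that $a_j = 0$. If $Y$ is a spherical harmonic of degree $j$ on $S^2$,
then $\psi_k(\beta) Y(\zeta) / \cos\beta$ is a spherical harmonic of
degree $k - 1$ on $S^3$.

Expand $v_\zeta$, as a function of $\zeta$, in an orthonormal basis of
spherical harmonics on $S^2$. Both $\langle g, T g \rangle$ and
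$\int Q(v_\zeta)\, d\zeta$ split into sums over this basis. A basis
element of degree $j$ with coefficient $v = \sum_k y_k \psi_k$
contributes $\sum_k \lambda_k y_k^2$ and $Q(v)$, respectively. For
$j = 0$ we have $y_2^2 = 4\mu^2$, and for $j = 1$ we have $y_2 = 0$
by~\eqref{eq:g}. So it suffices to prove, for each $j$, that
\begin{equation}
  \label{eq:sector}
  \sum_{k > j} \lambda_k y_k^2 + Q(v)
  + \tfrac15 \mathbf{1}_{j = 0}\, y_2^2 \geq 0,
  \qquad\text{assuming $y_2 = 0$ if $j = 1$.}
\end{equation}

Consider the three terms of $Q(v)$. A finite sum
$\varphi = \sum c_k \psi_k$ vanishes at $\pm\pi/2$, so the variational
principle for $\Gamma$ and~\eqref{eq:gegenbauer} give
\[
  \iint \Gamma\, v\, v \geq 2 \int v \varphi
  - \int (\varphi'^2 + \kappa^2 \varphi^2)
  \geq \sum_k \bigl( 2 c_k y_k - (k^2 - \ell + \kappa^2) c_k^2 \bigr).
\]
Optimizing over the $c_k$ yields
$\iint \Gamma v v \geq \sum_k y_k^2 / (k^2 - \ell + \kappa^2)$. We
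discard the second term of $Q$ unless $j = 4$. In that case $\psi_5$ is
proportional to $\cos^5\beta$ and
$(\int v \cos^5\beta)^2 = (63\pi/256) y_5^2$. Lastly,
$\int v^2 \sin^2\beta = \sum_{k > j} (a_{k-1} y_{k-1} + a_k y_{k+1})^2$,
where $y_j = 0$.

Substitute $y_k = \sqrt{k}\, u_k$, with $u_j = 0$, and write
\[
  z_k = k - \frac{\ell}{k}, \qquad
  \xi_k = \frac{20 \cos k\theta}{9 \sin^2\theta}, \qquad
  H_k = \frac{40k/3}{k^2 - \ell + 49/4}.
\]
Since $\xi_{k-1} - \xi_{k+1} = (40/9) k \lambda_k$, the left-hand side
of~\eqref{eq:sector}, multiplied by $40/9$, is at least
\begin{equation}
  \label{eq:tridiagonal}
  \sum_{k > j} (d_k u_k^2 + L_k), \qquad\text{where}\quad
  L_k = \bigl( \sqrt{z_k - 1}\, u_{k-1}
  + \sqrt{z_k + 1}\, u_{k+1} \bigr)^2
\end{equation}
and
\[
  d_k = \xi_{k-1} - \xi_{k+1} + H_k
  + \tfrac{16}{9} \mathbf{1}_{(j,k) = (0,2)}
  + \tfrac{63\pi}{256} \mathbf{1}_{(j,k) = (4,5)}.
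\]
All the series here and below converge absolutely, because
$\sum k u_k^2 < \infty$. To four decimals,
\[
  \begin{array}{lllll}
    \xi_0 = 4.2323, & \xi_1 = -2.9167, & \xi_2 = -0.2121,
    & \xi_3 = 3.2091, & \xi_4 = -4.2110,\\
    \xi_5 = 2.5950, & \xi_6 = 0.6343, & \xi_7 = -3.4693,
    & \xi_8 = 4.1475, & \xi_9 = -2.2472,
  \end{array}
\]
and for every $k$,
\begin{equation}
  \label{eq:xi}
  \xi_{k-1}^2 + \xi_{k+1}^2
  = \xi_0^2 (1 + \cos 2\theta \cos 2k\theta) \leq 18.82.
\end{equation}

\smallskip\noindent
\textit{Step 2: cancelling the oscillation.}
Let $R_k = (z_k^2 + \xi_k^2 - 1)^{1/2}$ and $\epsilon_k = R_k - z_k$,
so that
\begin{equation}
  \label{eq:eps}
  \epsilon_k \leq (\xi_k^2 - 1) / (2 z_k).
\end{equation}
We have
\[
  L_k \geq (\xi_k - 1 - \epsilon_k) u_{k-1}^2
  + (1 - \xi_k - \epsilon_k) u_{k+1}^2,
\]
since the difference of the two sides is
$(\sqrt{R_k - \xi_k}\, u_{k-1} + \sqrt{R_k + \xi_k}\, u_{k+1})^2$.
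Apply this for all $k \geq \max\{7, j + 2\}$. Also $z_{j+1} = 1$, so
$L_{j+1} = 2 u_{j+2}^2$. Collecting the resulting coefficients of
$u_k^2$, together with $d_k$, into $D_k$, we find
that~\eqref{eq:tridiagonal} is at least
\begin{equation}
  \label{eq:diagonal}
  \sum_{k > j} D_k u_k^2 + \sum_{j + 2 \leq k \leq 6} L_k.
\end{equation}

\smallskip\noindent
\textit{Step 3: $D_k \geq 0$ for all $k \notin \{2, 5\}$.}
Suppose first that $k \geq 8$ and $k \geq j + 3$. Then
$D_k = H_k - \epsilon_{k-1} - \epsilon_{k+1}$. Put
\[
  \delta = 1 + \frac{\ell}{k^2 - 1}, \qquad z = k(2 - \delta), \qquad
  \eta = \frac{\delta + 45/4}{k},
\]
so that $z_{k \pm 1} = z \pm \delta$ and $H_k = (40/3)/(z + \eta)$.
By~\eqref{eq:xi} and the concavity of the square root,
$\epsilon_{k-1} + \epsilon_{k+1} \leq 2\sigma$, where
$\sigma = (z^2 + \delta^2 + 8.41)^{1/2} - z$. Moreover,
\[
  2\sigma (z + \eta) \leq 2\sigma z + \sigma^2 + \eta^2
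  = \delta^2 + \eta^2 + 8.41.
\]
So $D_k \geq 0$ as soon as $\delta^2 + \eta^2 \leq 4.92$. This holds
because $\ell \leq (k-3)(k-2)$, which bounds $(\delta, \eta)$ by
$(1.48, 1.60)$ for $k = 8$, by $(1.66, 1.44)$ for $9 \leq k \leq 13$,
and by $(2, 0.95)$ for $k \geq 14$.

Next let $k \geq 8$ and $k \in \{j + 1, j + 2\}$. Then
$D_k = B_k - (\epsilon_{k+1} - \xi_{k-1})$, where
\[
  \begin{aligned}
    B_k &= \frac{40k/3}{k + 49/4} - 1, &\quad
    z_{k+1} &= \frac{3k+1}{k+1} \in \Bigl[\frac{25}{9}, 3\Bigr]
    &\quad &\text{if $k = j + 1$},\\
    B_k &= \frac{40k/3}{3k + 41/4} + 1, &
    z_{k+1} &= \frac{5k-1}{k+1} \in \Bigl[\frac{13}{3}, 5\Bigr]
    & &\text{if $k = j + 2$}.
  \end{aligned}
\]
By~\eqref{eq:xi} and~\eqref{eq:eps},
\[
  \epsilon_{k+1} - \xi_{k-1}
  \leq \frac{17.82 - \xi_{k-1}^2}{2 z_{k+1}} - \xi_{k-1}
  \leq \frac{8.91}{z_{k+1}} + \frac{z_{k+1}}{2}.
\]
In the two cases the last expression is at most $4.60$ and $4.29$,
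respectively, while for $k \geq 10$ we have $B_k \geq 4.99$ and
$B_k \geq 4.31$. For $k = 9$ the middle expression is negative and
$B_9 > 0$. For $k = 8$, inequality~\eqref{eq:eps} bounds
$\epsilon_9 - \xi_7$ by $4.21$ and $3.94$, while $B_8 \geq 4.26$ and
$B_8 \geq 4.11$.

For $k \in \{6, 7\}$ we have $k^2 + 49/4 \leq (k+1)^2$,
so~\eqref{eq:eps} gives
\[
  D_k \geq \xi_{k-1} - 1 + H_k - \epsilon_{k+1}
  \geq \xi_{k-1} - 1
  + \frac{40k/3 - (k+1)(\xi_{k+1}^2 - 1)/2}{(k+1)^2 - \ell}.
\]
The numerator exceeds $28$ in both cases. Hence $D_6 > \xi_5 - 1 > 0$
and $D_7 > \xi_6 - 1 + 28/64 > 0$. For $k \in \{1, 3, 4\}$ we have
$D_k \geq \xi_{k-1} - \xi_{k+1} > 0$.

\smallskip\noindent
\textit{Step 4: the indices $2$ and $5$.}
Since $u_2 = 0$ when $j = 1$, the pairs $(j, k)$ left are $(0, 2)$ and
$(j, 5)$ with $j \leq 4$. For each of them we choose $k' = k \pm 2$ and
use the term $L_{(k+k')/2} = (\sqrt{p}\, u_k + \sqrt{q}\, u_{k'})^2$
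of~\eqref{eq:diagonal}. Minimizing over $u_{k'}$ gives
\[
  L_{(k+k')/2} + D_{k'} u_{k'}^2 \geq \frac{p D_{k'}}{q + D_{k'}}\, u_k^2.
\]
The last three columns below are lower bounds. They come from
$D_k = d_k + 2 \cdot \mathbf{1}_{k = j+2}$ for $k \leq 5$ and from
$D_7 = \xi_6 - 1 + H_7 - \epsilon_8$, with the exact value of
$\epsilon_8$.
\[
  \begin{array}{ccc|cc|ccc}
    j & k & k' & p & q & D_k & D_{k'} & p D_{k'} / (q + D_{k'})\\
    \hline
    0 & 2 & 4 & 2   & 4    & -0.71  & 2.50 & 0.76\\
    0 & 5 & 3 & 5   & 3    & -3.06  & 5.88 & 3.31\\
    1 & 5 & 3 & 9/2 & 5/2  & -2.96  & 8.07 & 3.43\\
    2 & 5 & 3 & 7/2 & 3/2  & -2.72  & 6.62 & 2.85\\
    3 & 5 & 7 & 3   & 5    & -0.206 & 0.38 & 0.211\\
    4 & 5 & 7 & 5/3 & 11/3 & -0.208 & 0.58 & 0.227
  \end{array}
\]
In each row $D_k + p D_{k'}/(q + D_{k'}) > 0$, and the two rows with
$j = 0$ use different terms of~\eqref{eq:diagonal}.
So~\eqref{eq:diagonal} is nonnegative, which proves~\eqref{eq:sector}.
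\end{proof}

The second bound uses the pointwise constraint in~\eqref{eq:g}.

\begin{lemma}
  \label{lem:charging}
  If $\mu \leq 1/40$, then
  $\Qcal(g) \leq 0.999 \int w |g|\, d\omega$.
\end{lemma}

\begin{proof}
Suppose $N$ is a symmetric nonnegative kernel, $0 \leq \phi \leq 1$,
and $b$ is a real measurable function. By symmetry,
\begin{equation}
  \label{eq:charge}
  \iint N(x, y) \phi(x) \phi(y)\, dx\, dy \leq
  2 \int \phi(x) \int_{b(y) \leq b(x)} N(x, y)\, dy\, dx.
\end{equation}
Apply this first on $S^3$, with $N = |x_1 y_1|$, $\phi = |g|$, and
$b = |x_1|$. Since
$\int_{|y_1| \leq s} |y_1|\, d\omega \leq 2s^2/\pi$, and since keeping
the factor $\phi(y)$ bounds the same inner integral by $\mu$, we obtain
\[
  \frac45 \mu^2 \leq \frac85 \int |g|\, |x_1|
  \min\Bigl\{ \frac{1}{40}, \frac{2 x_1^2}{\pi} \Bigr\}\, d\omega
  \leq \int |g|\, |x_1|\, \chi\, d\omega,
\]
where $\chi(\beta) = \min\{0.04,\ 1.02 \sin^2\beta\}$.

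Now fix $\zeta$. The function $v_\zeta$ is nonnegative for $\beta > 0$
and nonpositive for $\beta < 0$, so the cross terms between these two
halves in $Q(v_\zeta)$ are nonpositive. As $Q$ is invariant under
$\beta \mapsto -\beta$, it is enough to bound $Q(\phi \cos\beta)$ for
$\phi\colon (0, \pi/2) \to [0, 1]$. Apply~\eqref{eq:charge} to the
second term of $Q$, ordering points by $\beta$, and to the first term,
ordering them by
\[
  b = \min\{\beta, \pi/2 - \beta\}.
\]
Integrating over $\zeta$, we arrive at
$\Qcal(g) \leq \int \Phi(|\beta|)\, |g|\, d\omega$, where
\begin{multline*}
  \Phi(\beta) = \frac{6}{\cos\beta}
  \int_{[0, b] \cup [\pi/2 - b, \pi/2]} \Gamma(\beta, \gamma)
  \cos\gamma\, d\gamma\\
  + 0.09 \cos^4\beta \int_0^\beta \cos^6\gamma\, d\gamma
  + 0.9 \sin^2\beta + \chi(\beta) \sin\beta.
\end{multline*}
We must show that $\Phi \leq 0.999 w$ on $(0, \pi/2)$.

For $0 < b \leq \pi/4$ put $r(b) = e^{\kappa(2b - \pi/2)}$ and
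\begin{align*}
  I(b) &= \frac{6}{7 \sin b} \int_0^b e^{-\kappa(b - \gamma)}
  \cos\gamma\, d\gamma
  = \frac{24}{371} \Bigl( 1 + \kappa\,
  \frac{\cos b - e^{-\kappa b}}{\sin b} \Bigr),\\
  J(b) &= \frac{12 e^{-\kappa b}}{7 \sin b} \int_0^b
  \sinh \kappa\gamma\, \sin\gamma\, d\gamma
  = \frac{24}{371} \bigl( \kappa (1 + e^{-2\kappa b})
  - (1 - e^{-2\kappa b}) \cot b \bigr).
\end{align*}
Use the last bound of~\eqref{eq:green} for $\gamma \in [0, b]$ and the
middle one for $\gamma \in [\pi/2 - b, \pi/2]$. Together with
$\int_0^\beta \cos^6\gamma\, d\gamma \leq \min\{\sin\beta, 1/2\}$, this
gives
\begin{align}
  \Phi(b) \cot b &\leq I + r J + 0.09 \cos^5 b + 0.45 \sin 2b
  + \chi(b) \cos b \leq F^-(b) + F^+(b), \label{eq:low}\\
  \Phi(\pi/2 - b) &\leq G^-(b) + G^+(b), \label{eq:high}
\end{align}
where
\[
  \begin{aligned}
    F^- &= I + 0.09 \cos^5 b + 0.04 \cos b, &\qquad
    F^+ &= r J + 0.45 \sin 2b,\\
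    G^- &= 0.9 \cos^2 b + 0.04 \cos b, &
    G^+ &= J + r I + 0.045 \sin^4 b.
  \end{aligned}
\]
Changing variables, we can also write
\[
  I = \frac67 \int_0^1 e^{-\kappa(b - \arcsin(\tau \sin b))}\, d\tau,
  \qquad
  J = \frac67 \int_0^b \bigl( e^{-\kappa\tau} - e^{-\kappa(2b - \tau)}
  \bigr) \frac{\sin(b - \tau)}{\sin b}\, d\tau.
\]
The derivative of $b - \arcsin(\tau \sin b)$ in $b$ lies in $[0, 1]$,
so $I$ decreases and $rI$ increases. The second formula shows that $J$
increases and that $J \leq 6b/7$. Hence $F^-$ and $G^-$ decrease on
$(0, \pi/4]$, while $F^+$ and $G^+$ increase. On the interval between
two consecutive columns of Table~\ref{tab:values}, the right-hand sides
of~\eqref{eq:low} and~\eqref{eq:high} are therefore at most the
decreasing part at the left end plus the increasing part at the right
end.

\begin{table}[htb]
  \centering\small
  \setlength{\tabcolsep}{4.5pt}
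  \begin{tabular}{c|ccccccccccc}
    $b$ & 0 & 0.2 & 0.25 & 0.3 & 0.35 & 0.4 & 0.5 & 0.6 & 0.7 & 0.76
    & $\pi/4$\\
    \hline
    $F^-$ & & & 0.686 & 0.639 & 0.595 & 0.554 & 0.480 & 0.415 & 0.358
    & 0.327 &\\
    $F^+$ & & & & 0.257 & 0.294 & 0.330 & 0.395 & 0.457 & 0.528 & 0.584
    & 0.613\\
    \hline
    $G^-$ & 0.940 & 0.904 & 0.884 & 0.860 & 0.832 & 0.801 & 0.729
    & 0.647 & 0.558 & 0.502 &\\
    $G^+$ & & 0.053 & 0.071 & 0.089 & 0.109 & 0.129 & 0.175 & 0.236
    & 0.327 & 0.405 & 0.445
  \end{tabular}
  \caption{Upper bounds for the four monotone functions.}
  \label{tab:values}
\end{table}

The table gives $\Phi(\pi/2 - b) \leq 0.993$ for $b \leq 0.76$, and
there $w(\pi/2 - b) = 1$ because $\tan 0.76 < 0.951$. For
$0.76 \leq b \leq \pi/4$ it gives $\Phi(\pi/2 - b) \leq 0.947$, and
there $w(\pi/2 - b) \geq 0.951$. So $\Phi \leq 0.999 w$ on
$[\pi/4, \pi/2)$.

The table also gives $\Phi(b) \cot b \leq 0.95$ for
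$0.25 \leq b \leq \pi/4$. For $b \leq 0.25$ we have
$r J \leq 0.021 b$ and
$\chi(b) \leq (0.04 \cdot 1.02)^{1/2} \sin b \leq 0.202 b$. By
Chebyshev's integral inequality,
$I \leq (6/7)(1 - e^{-\kappa b})/(\kappa b)$. Thus the first inequality
in~\eqref{eq:low} yields
\[
  \Phi(b) \cot b \leq \frac67 \cdot \frac{1 - e^{-\kappa b}}{\kappa b}
  + 0.09 + 1.13 b.
\]
The right-hand side is convex, tends to $0.9471\ldots$ as $b \to 0$,
and equals $0.9437\ldots$ at $b = 0.25$. Hence
$\Phi(b) \leq 0.95 \tan b \leq 0.999 w(b)$ on all of $(0, \pi/4]$.
\end{proof}

The three lemmas now combine as follows.

\begin{proof}[Proof of Theorem~\ref{thm:sphere}]
Take $a = (1, 0, 0, 0)$, so that the integral in the statement equals
$2\mu$. If $\mu \geq 1/40$, the claim follows from
Lemma~\ref{lem:expand}. Otherwise Lemmas~\ref{lem:spectral}
and~\ref{lem:charging} give
$\langle g, T g \rangle \geq -0.999 \int w |g|\, d\omega$. Since
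$w \geq 0.95 |x_1|$, the identity of Lemma~\ref{lem:expand} shows that
\[
  \langle f, T f \rangle - \KGW(t) \geq 0.004 \int w |g|\, d\omega
  \geq 0.002 \mu. \qedhere
\]
\end{proof}


\section{Bad instances of rank four}
\label{sec:instances}

The definition of $\alpha_4$ does not require the four-dimensional
solution to be optimal for $\sdp_\infty$, whereas the conjecture of
Avidor and Zwick concerns instances whose optimal solution has low
rank. The following theorem shows that this restriction does not help:
no rounding procedure can guarantee more than $\alphaGW$ times the
value of the relaxation on such instances. It also gives a proof of
$\alpha_n = \alphaGW$ for $n \geq 4$ that does not
use~\eqref{eq:program}.

\begin{theorem}
  \label{thm:instances}
  For every $\epsilon > 0$ there is a finite graph with nonnegative
  weighted adjacency matrix $A \neq 0$ such that
  $\sdp_1(A) \leq (\alphaGW + \epsilon) \sdp_\infty(A)$ and every
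  optimal solution of $\sdp_\infty(A)$ has rank at most~$4$.
\end{theorem}

The instances are discretizations of the sphere, as in Feige and
Schechtman~\cite{FS} and in Oliveira and Vallentin~\cite[\S4.1]{OV}.
The bound on the rank comes from the gap between $\lambda_2$ and the
other eigenvalues of~$T$.

\begin{proof}
Fix $0 < \eta \leq 0.01$. The eigenvalues of $T_s$ are continuous in
$s$ and tend to~$0$ as $k \to \infty$, uniformly for $s$ near $t$.
Hence $T_s \to T$ in operator norm as $s \to t$. Choose a continuous
probability density $\rho$, symmetric about $t$ and supported in a
short enough subinterval of $(-1, 0)$, so that
$T' = \int \rho(s) T_s\, ds$ satisfies $\|T' - T\| \leq \eta$. The
operator $T'$ has a bounded, symmetric, nonnegative kernel that
vanishes near the diagonal. It fixes the constants, multiplies linear
functions by $t$, and has no eigenvalue below $-1/4$ on the orthogonal
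complement of the linear functions.

Let $\Pcal$ be a finite partition of $S^3$ into sets of positive
measure; below, $o(1)$ refers to its maximum cell diameter tending
to~$0$. Put $A(X, Y) = \langle \mathbf{1}_X, T' \mathbf{1}_Y \rangle$
for $X, Y \in \Pcal$. This matrix is symmetric and nonnegative, and its
diagonal is zero once $\Pcal$ is fine enough. Regard a solution
$v\colon \Pcal \to S^{d-1}$ as a vector-valued step function on $S^3$;
its objective value is then $1 - \langle v, T' v \rangle$.
Theorem~\ref{thm:sphere}, and the solution that maps each cell to one
of its points, give
\[
  \sdp_1(A) \leq 1 - \KGW(t) + \eta \qquad\text{and}\qquad
  \sdp_\infty(A) \geq 1 - t - o(1).
\]
For small $\eta$ and fine $\Pcal$ this is the required ratio.

Let $v\colon \Pcal \to S^{d-1}$ be optimal for $\sdp_\infty(A)$ and let
$x \mapsto Bx$ be its orthogonal projection onto the linear maps. Then
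\[
  t + o(1) \geq \langle v, T' v \rangle
  \geq t + (|t| - 1/4) \|v - Bx\|_2^2,
\]
so $\|v - Bx\|_2 = o(1)$, and in particular
$\int (|Bx| - 1)^2\, d\omega = o(1)$. The $4 \times 4$ matrix
$B^{\mathsf T} B$ is positive semidefinite with trace at most~$4$, so
by compactness it tends to the identity. Since the kernel of $T'$ is
bounded, $(T'v)(x) = t Bx + o(1)$ uniformly in $x$. All these estimates
are uniform in $v$ and $d$. So for fine enough $\Pcal$ the vector
\[
  W(X) = \sum_{Y \in \Pcal} A(X, Y) v(Y) = \int_X T' v\, d\omega
\]
has length at least $\omega(X)/2$ for every cell $X$.

Changing $v(X)$ alone cannot improve the objective, so
$W(X) = -|W(X)|\, v(X)$. For $c \in \R^d$ the function
$\varphi = c \cdot v$ therefore satisfies
\[
  \langle \varphi, T' \varphi \rangle
  = -\sum_{X \in \Pcal} |W(X)|\, \varphi(X)^2
  \leq -\tfrac12 \|\varphi\|_2^2.
\]
Thus no nonzero function of this form is orthogonal to all of
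$x_1, \dots, x_4$. The space of these functions has dimension at
most~$4$, and its dimension is the rank of~$v$.
\end{proof}


\end{document}
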